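\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Conv}[Thm]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\MS}{\mathrm{SS}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sHom}{R\mathcal{H}om}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
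\numberwithin{equation}{section}

\begin{document}

\title{A signature obstruction to positive loops of contactomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an equivariant signature to the sheaf kernels which quantize contactomorphisms of the unit cotangent bundle of a topological space form $B$. With its help we show that a positive loop of contactomorphisms of $S^*B$ imposes quadratic relations on the Atiyah--Singer invariant of $B$. This sharpens the contact Bott--Samelson theorem. The new obstruction is not homotopy invariant, and it applies to manifolds whose cotangent fibres do lie on positive Legendrian loops.
\end{abstract}
\maketitle

\section{Introduction}

Let $B$ be a closed connected manifold of dimension $n\geq2$ and let $(S^*B,\xi)$ be its unit cotangent bundle. A loop in $\Cont(S^*B,\xi)$ is \emph{positive} if its contact Hamiltonian is positive. Periodic geodesic flows are the basic examples. In \cite{AF} Albers and Frauenfelder prove that there is no positive loop if $\pi_1(B)$ is finite and the rational cohomology ring of $B$ needs at least two generators. Infinite fundamental groups are excluded by Chernov and Nemirovski \cite{CN}. The strongest result known to us is due to Frauenfelder, Labrousse and Schlenk \cite{FLS}, see also Dahinden \cite{Dah}. If there is a positive loop, then $\pi_1(B)$ is finite and the universal cover of $B$ has the integral cohomology ring of a compact rank one symmetric space.

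In odd dimensions $n=2d-1$ this leaves the manifolds $B=X/G$, where $X$ is a homotopy sphere and $G$ is a finite group acting freely. In this article we show that many of them admit no positive loop either. The obstruction is expressed by the invariant of Atiyah and Singer \cite[Section 7]{AS}. Since odd-dimensional bordism groups of $BG$ are finite, there are $r\geq1$ and a compact oriented free $G$-manifold $M$ whose boundary consists of $r$ copies of $-X$. One sets
\begin{equation}\label{eqn:rho}
\rho(g):=\tfrac1r\,\sign(g,M),\qquad g\in G\setminus\{1\}\;.
\end{equation}
For a unitary action in which $g$ has eigenvalues $\lambda_1,\dots,\lambda_d$, this equals $\prod_j\frac{\lambda_j+1}{\lambda_j-1}$ up to an overall sign convention. That sign, like the orientation of $X$, plays no role in our main theorem.

\begin{Thm}\label{thm:main_intro}
Let $B$ be a closed manifold of odd dimension $n\geq3$ whose universal cover is a homotopy sphere. Assume that $\pi_1(B)$ contains elements $g\neq h$ with
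\begin{equation}
g^2=h^2\neq1\qquad\text{and}\qquad\rho(g)\rho(h)\neq1\;.
\end{equation}
Then there is no positive loop in $\Cont(S^*B,\xi)$.
\end{Thm}

If $G$ has even order, it contains a unique involution $\tau$, which is central \cite{Mil}. A positive loop therefore forces
\begin{equation}\label{eqn:law}
\rho(g)\rho(\tau g)=1\qquad\text{for all }g\in G\setminus\{1,\tau\}\;.
\end{equation}
For linear actions this is the identity $\cot\cdot\tan=1$. For general actions it is a severe restriction.

\begin{Cor}\label{cor:intro}
\begin{enumerate}
\item Let $B=X/G$ have odd dimension $n\geq5$, and let $|G|$ be even and larger than $2$. Then there are infinitely many pairwise non-homeomorphic smooth manifolds which are simple homotopy equivalent to $B$ and whose unit cotangent bundles admit no positive loop.
\item In each dimension $n\equiv1\bmod4$, only finitely many diffeomorphism types of closed manifolds with fundamental group $\Z/4$ or $\Z/6$ have a unit cotangent bundle with a positive loop.
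\end{enumerate}
\end{Cor}

The obstructions in \cite{AF,CN,FLS} depend only on the homotopy type of $B$, and they already exclude positive Legendrian loops of a fibre $S_q^*B$. Theorem \ref{thm:main_intro} is out of reach of any argument of that kind.

\begin{Thm}\label{thm:Legendrian_intro}
Let $N\geq4$ be even and $n\geq7$ odd. There are infinitely many pairwise non-homeomorphic closed smooth $n$-manifolds $B$ with $\pi_1(B)=\Z/N$ such that a fibre of $S^*B$ lies on a positive Legendrian loop, while $\Cont(S^*B,\xi)$ contains no positive loop.
\end{Thm}

The proof of Theorem \ref{thm:main_intro} uses the sheaf quantization of Guillermou, Kashiwara and Schapira \cite{GKS}. A positive loop writes a non-zero power of the twist $\Theta$ along the zero section as a product of kernels supported near the diagonal of $X\times X$. We define a real number $I(K)$ for invertible kernels $K$. It vanishes on kernels supported near the diagonal, it is additive up to signs, and $I(\Theta)=\rho(g)\rho(h)-1$.

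We do not obtain a complete list of the manifolds with positive loops, see Remark \ref{rmk:limits}.

\section{Positive contact isotopies and their kernels}\label{sec:kernels}

\begin{Conv}
Throughout, $X$ is an oriented homotopy sphere of dimension $n=2d-1\geq3$ with a free action of a finite group $G$, and $B=X/G$. The action preserves the orientation by the Lefschetz theorem. We fix a real analytic structure and an analytic metric on $B$ and lift them to $X$. Sheaves are sheaves of real vector spaces, all functors are derived, and constructible means $\R$-constructible in the sense of \cite{KS}. We identify coorientation preserving contactomorphisms of $S^*X$ with homogeneous symplectomorphisms of $T^*X\setminus0$.
\end{Conv}

For a constructible complex $F$ on a manifold we set $F^*:=\sHom(F,\R)$. Its microsupport is $\MS(F^*)=-\MS(F)$. By \cite[Proposition 5.4.14]{KS},
\begin{equation}\label{eqn:nonchar}
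\MS(F)\cap\MS(F')\subset0\quad\Longrightarrow\quad F^*\otimes F'\cong\sHom(F,F')\quad\text{and}\quad(F^*\otimes F')^*\cong F\otimes F'^*\;.
\end{equation}
We also use the microsupport estimates for tensor products and proper direct images from \cite[Section 5.4]{KS}.

A \emph{kernel} is a complex $K$ on $X\times X$. We indicate pull-backs by writing variables and denote the direct image along the variable $y$ by $\int_y$. Thus
\begin{equation}
(K\circ K')(x,z)=\int_yK(x,y)\otimes K'(y,z),\qquad K^t(x,y)=K(y,x)\;.
\end{equation}
The unit for composition is the constant sheaf $\R_\Delta$ on the diagonal. For a contactomorphism $\phi$ we set $\Lambda_\phi:=\{(\phi(p),-p)\mid p\in T^*X\setminus0\}$. The group $G$ acts diagonally on $X\times X$.

\begin{Def}
A bounded, constructible, $G$-equivariant kernel $K$ is \emph{admissible} if
\begin{enumerate}
\item[(K1)] $\MS(K)\subset\Lambda_\phi\cup0$ for a contactomorphism $\phi$ commuting with $G$, and
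\item[(K2)] $K^{-1}:=K^{*t}[n]$ satisfies $K^{-1}\circ K\cong K\circ K^{-1}\cong\R_\Delta$ equivariantly.
\end{enumerate}
We say that $K$ \emph{covers} $\phi$. Fix $\delta>0$ with $\dist(x,ax)\geq2\delta$ for all $x\in X$ and $a\in G\setminus\{1\}$. We call $K$ \emph{small} if its support lies in $\{\dist<\delta\}$.
\end{Def}

Shifts, transposes and inverses of admissible kernels are admissible. If $K$ and $K'$ cover $\phi$ and $\phi'$, then $K\circ K'$ is admissible and covers $\phi\phi'$. Indeed, (K1) follows from the microsupport estimates. By \eqref{eqn:nonchar} and Verdier duality $(K\circ K')^*\cong K^*\circ K'^*[n]$, which gives (K2).

Fix $0<\epsilon<\delta$ smaller than the injectivity radius. The inward conormal bundle of $\{\dist\leq\epsilon\}$ is $\Lambda_{\phi_0}$, where $\phi_0$ is the geodesic flow at time $-\epsilon$. The projection of the Legendrian $\Lambda_{\phi_0}/\R_{>0}$ to $X\times X$ is an embedding, and this is an open condition. Hence the identity has a $C^\infty$-open neighborhood $\mathcal U$ with the following property. For $\psi\in\mathcal U$ the set $\Lambda_{\psi\phi_0}$ is the inward conormal bundle of a closed domain $Z_\psi\subset\{\dist<\delta\}$. This domain depends smoothly on $\psi$, and it is a bundle of closed balls over both factors.

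\begin{Lemma}\label{lem:small}
If $\psi\in\mathcal U$ is analytic and commutes with $G$, then $\R_{Z_\psi}$ and its inverse are small admissible kernels.
\end{Lemma}

\begin{proof}
We argue as in \cite[Section 2]{GKS}. The domain $Z=Z_\psi$ is invariant and has analytic boundary, so only (K2) needs proof. The microsupport of $\R_Z^{*t}\circ\R_Z$ lies in $\Lambda_\id\cup0$. Hence this complex is locally constant on the connected set $X\times X\setminus\Delta$. It vanishes at points $(y,ay)$ with $a\neq1$ (for trivial $G$, shrink $\delta$), so it is supported on $\Delta$. There it equals $\int_x\R_{\operatorname{int}Z}$. This is equivariantly isomorphic to $\R[-n]$, since the slices of $\operatorname{int}Z$ are oriented open balls. The other composition is treated in the same way.
\end{proof}

We need the following result from \cite[Sections 3 and 4]{GKS}.

\begin{Thm}[Guillermou--Kashiwara--Schapira]\label{thm:GKS}
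Let $\{\varphi_t\}_{t\in J}$ be a contact isotopy of $S^*X$ with $\varphi_0=\id$ and homogeneous Hamiltonian $H_t$. Up to isomorphism there is a unique locally bounded complex $\K$ on $X\times X\times J$ with $\K_0\cong\R_\Delta$ and
\begin{equation}
\MS(\K)\setminus0\subset\big\{\big(\varphi_t(p),-p,t,-H_t(\varphi_t(p))\big)\big\}\;.
\end{equation}
Each $\K_t$ is invertible, and $F_t:=\K_t\circ F$ satisfies $\MS(F_t)\setminus0=\varphi_t(\MS(F)\setminus0)$ for every bounded complex $F$ on $X$. If $H_t\geq0$, there are morphisms $F_s\to F_t$ for $s\leq t$ which are compatible with composition and induce isomorphisms on $H^*(X;\,\cdot\,)$.
\end{Thm}

\begin{Prop}\label{prop:loop}
Assume that $S^*B$ admits a positive loop, and let $x_0\in X$. Then there is a composition $E$ of small admissible kernels such that $E$ covers the identity and $E\circ\R_{x_0}$ is not isomorphic to a shift of $\R_{x_0}$.
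\end{Prop}

\begin{proof}
An iterate of the loop lifts to a positive loop $\{\varphi_t\}_{t\in[0,1]}$ of $S^*X$ commuting with $G$. Choose $0=t_0<\dots<t_l=1$ such that $\varphi_t\varphi_{t_i}^{-1}\in\mathcal U$ for $t\in[t_i,t_{i+1}]$.

We may assume that all $\varphi_{t_i}$ are analytic. To see this, approximate the Hamiltonian by an invariant analytic one. The new isotopy consists of analytic maps and ends $C^\infty$-close to the identity. A contactomorphism of $S^*B$ close to the identity is joined to it by a $C^\infty$-small contact isotopy. So a small correction on $(t_{l-1},1]$ makes the path end at the identity again. If the approximation is good enough, positivity and the condition on the subdivision are preserved.

Let $\K$ quantize $\{\varphi_t\}$. The two families
\begin{equation}
\K_t\circ\K_{t_i}^{-1}\qquad\text{and}\qquad\R_{Z_{\psi}}\circ\R_{Z_\id}^{-1},\quad\psi=\varphi_t\varphi_{t_i}^{-1},
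\end{equation}
both quantize the isotopy $\varphi_t\varphi_{t_i}^{-1}$ on a neighborhood of $[t_i,t_{i+1}]$. By uniqueness they are isomorphic. Lemma \ref{lem:small} now shows that $\K_1$ is isomorphic, forgetting the group action, to a composition $E$ of small admissible kernels. It covers $\varphi_1=\id$.

Set $F_t:=\K_t\circ\R_{x_0}$ and suppose that $F_1$ is a shift of $\R_{x_0}$. The morphism $F_0\to F_1$ is an isomorphism on cohomology, and both complexes are supported at a point. Hence it is an isomorphism. It factors through $F_t$, so $F_0$ is a direct summand of $F_t$. Comparing microsupports gives $\varphi_t^{-1}(S^*_{x_0}X)\subset S^*_{x_0}X$ for all $t$. The fibre is Legendrian, so this contradicts positivity.
\end{proof}

\section{A local index for self-dual complexes}\label{sec:index}

Let $\Gamma$ be a cyclic group of even order with generator $\gamma$, and let $\Gamma_0:=\langle\gamma^2\rangle$. By a \emph{space} we mean an invariant, locally closed, bounded subanalytic subset $Y$ of a representation of $\Gamma$. Examples are compact analytic $\Gamma$-manifolds $M$, their open cones $CM:=M\times[0,1)/M\times\{0\}$, and products of these. We work in the bounded derived category of $\Gamma_0$-equivariant sheaves on $Y$, and only with complexes whose extension by zero is constructible. The dualizing complex is denoted by $\om_Y$.

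A \emph{pairing of dimension $k$} on a complex $A$ is a morphism
\begin{equation}
b:A\otimes\gamma^*A\to\om_Y[-k]\;.
\end{equation}
Pulling back by $\gamma$, identifying $\gamma^*\gamma^*A$ with $A$, and exchanging the factors gives another pairing $b^\dagger$. We call $b$ \emph{non-degenerate} if it identifies $A$ with $\D A:=\sHom(\gamma^*A,\om_Y[-k])$. A \emph{form of dimension $k=2l$} is a non-degenerate pairing with $b^\dagger=(-1)^lb$.

The Witt group of forms of dimension $k$ is denoted by $\W_k(Y)$. It is one of Balmer's Witt groups \cite{Bal} for the duality $\D$. For Witt groups of sheaves we refer to Cappell--Shaneson \cite{CS} and Woolf \cite{Woo}. We use three standard facts.

\begin{enumerate}
\item[(W1)] Exact functors compatible with the dualities induce homomorphisms of Witt groups. This applies to proper direct images, restrictions to open sets, and external products with a form. It also applies to tensor products with orthogonal representations, so Witt groups are modules over the real representation ring $RO(\Gamma)$.
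\item[(W2)] For closed invariant $Y'\subset Y$, the maps $\W_k(Y')\to\W_k(Y)\to\W_k(Y\setminus Y')$ are part of a natural long exact sequence. Its other terms are the Witt groups of these three spaces for the shifted dualities \cite[Theorem 6.2]{Bal}.
\item[(W3)] Let $(A,b)$ be a form and $S\to A$ a morphism along which $b$ pulls back to zero. Let $S^\perp\to A$ be the fibre of the dual morphism $A\to\D S$. Then there is a lift $S\to S^\perp$ whose cone $A'$ carries a form $b'$ with $[A',b']=[A,b]$, such that $b$ and $b'$ have the same pull-back to $S^\perp$. This is sub-Lagrangian reduction \cite[Section 4]{Bal}, or algebraic surgery \cite{Ran}.
\end{enumerate}

Suppose that $Y$ is a point and $(A,b)$ is a form of dimension $2l$. Then $H:=H^l(A)\oplus H^l(\gamma^*A)$ is a representation of $\Gamma$. The pairing gives it an invariant non-degenerate symmetric bilinear form, for which both summands are isotropic. We set
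\begin{equation}
\sign(A,b):=\tfrac12\sign(\gamma,H)\in\R\;.
\end{equation}
This defines a homomorphism on $\W_{2l}(\mathrm{pt})$. It is $RO(\Gamma)$-linear if a representation acts on $\R$ through its character at $\gamma$. If $A$ is $\Gamma$-equivariant and $b$ comes from an invariant form on $A$, then $H$ is the tensor product of $H^l(A)$ with a hyperbolic plane whose axes are swapped by $\gamma$. In that case $\sign(A,b)=\sign(\gamma,H^l(A))$.

The next lemma is the localization argument of Atiyah and Segal \cite{ASe}. For a prime $p$ dividing $|\Gamma|$ let $\Gamma_p$ be the subgroup of index $p$, and set
\begin{equation}
u:=\prod_p\big(p-\R[\Gamma/\Gamma_p]\big)\in RO(\Gamma)\;.
\end{equation}
Then $u$ restricts to zero on every proper subgroup, while its character at $\gamma$ is non-zero.

\begin{Lemma}\label{lem:localization}
If $\gamma$ has no fixed point in $Y$, then a power of $u$ annihilates all Witt groups of $Y$.
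\end{Lemma}

\begin{proof}
Triangulate the closure of $Y$ equivariantly such that $Y$ is a union of open simplices. By (W2) it suffices to treat the case where $Y$ is the orbit of one open simplex. The stabilizer $\Gamma'$ of the simplex fixes its barycenter, so it is a proper subgroup. Write $u=R_+-R_-$ with orthogonal representations $R_\pm$. They are isometric over $\Gamma'$, and $Y$ maps equivariantly to $\Gamma/\Gamma'$. Hence they define isometric equivariant sheaves on $Y$, and $u$ acts by zero.
\end{proof}

\begin{Def}
Let the fixed point set $Y^\gamma$ be finite. By (W2) and Lemma \ref{lem:localization}, the map $\W_k(Y^\gamma)\to\W_k(Y)$ becomes an isomorphism after inverting $u$. Hence there is a unique $RO(\Gamma)$-linear homomorphism
\begin{equation}
\ind:\W_k(Y)\to\R
\end{equation}
which on forms supported on $Y^\gamma$ is the sum of the signatures at the fixed points. We call it the \emph{local index}.
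\end{Def}

\begin{Rmk}\label{rmk:index}
Uniqueness has the following consequences. The local index does not change under restriction to an invariant open neighborhood of $Y^\gamma$, nor under closed embeddings. For compact $Y$ it equals the signature of the direct image to a point. Shifting a form multiplies its index by a sign which depends only on the dimension and on the shift.
\end{Rmk}

\begin{Conv}
From now on, except in Section \ref{sec:fake}, we fix $g\neq h$ in $G$ with $g^2=h^2\neq1$. The order of $\Gamma$ is twice the order of $g^2$, and $\gamma$ acts on $X\times X$ by $(g,h)$. Since $\gamma^2$ acts diagonally, admissible kernels are $\Gamma_0$-equivariant. We set $V:=CX$, which is an oriented topological manifold of dimension $2d$. The only fixed point of $\gamma=(g,h)$ in $V\times V$ is the vertex $0$.
\end{Conv}

\begin{Lemma}\label{lem:constant}
The constant sheaf on $V\times V$ with its Poincar\'e duality form has index $\rho(g)\rho(h)$.
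\end{Lemma}

\begin{proof}
Let $M$ be as in \eqref{eqn:rho}. We may take it analytic with an analytic collar. Let $\widehat M$ be obtained by coning off the $r$ boundary components. Then $\sign(g,\widehat M)=r\rho(g)$, and likewise for $h$. By multiplicativity of the equivariant signature \cite[Section 6]{AS},
\begin{equation}
\sign(\gamma,\widehat M\times\widehat M)=r^2\rho(g)\rho(h)\;.
\end{equation}
On the other hand, $\gamma$ has $r^2$ fixed points in $\widehat M\times\widehat M$, each with a neighborhood isomorphic to $V\times V$. The claim follows from Remark \ref{rmk:index}.
\end{proof}

\section{A signature for admissible kernels}\label{sec:signature}

Let $M$ be an oriented analytic $\Gamma$-manifold and $F$ a constructible $\Gamma_0$-equivariant complex on $M$. We set
\begin{equation}
\N(F):=F^*\otimes\gamma^*F\;.
\end{equation}
Evaluating the first factor on the fourth, and the third on the second, gives a symmetric pairing
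\begin{equation}\label{eqn:pairing}
\N(F)\otimes\gamma^*\N(F)=F^*\otimes\gamma^*F\otimes\gamma^*F^*\otimes F\longrightarrow\R_M\;.
\end{equation}
Regarded as a pairing with values in $\om_M[-\dim M]$, it satisfies $b^\dagger=\pm b$ according to whether $\gamma$ preserves or reverses the orientation. By \eqref{eqn:nonchar} it is non-degenerate if
\begin{equation}\label{eqn:disjoint}
\MS(F)\cap\MS(\gamma^*F)\subset0\;.
\end{equation}
If $\MS(F_1)\cap-\MS(F_2)\subset0$, then $\N(F_1\otimes F_2)=\N(F_1)\otimes\N(F_2)$ with the product pairing.

An admissible kernel $K$ satisfies \eqref{eqn:disjoint}. Indeed, $\gamma^*\Lambda_\phi=\Lambda_{\phi g^{-1}h}$, and this is disjoint from $\Lambda_\phi$ because $g^{-1}h$ has no fixed point. We identify $X\times X\times(0,1)^2$ with an open subset of $V\times V$, and we denote by $c\N(K)$ the extension by zero of $\N(K)\boxtimes\R_{(0,1)^2}$.

\begin{Lemma}\label{lem:acyclic}
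The direct images of $\N(K)$ to both factors of $X\times X$ vanish, and $c\N(K)$ is a form of dimension $4d$ on $V\times V$.
\end{Lemma}

\begin{proof}
By equivariance and (K2),
\begin{equation}
\int_xK^*(x,y)\otimes K(gx,hy)=(K^{*t}\circ K)(y,g^{-1}hy)=0\;.
\end{equation}
The other direct image vanishes by the other half of (K2). Let $j$ be the inclusion of $X\times X\times(0,1)^2$. At a point outside its image, the stalk of $j_*(\N(K)\boxtimes\R)$ is the cohomology of $\N(K)$ over $X\times\{y\}$, over $\{x\}\times X$, or over $X\times X$. All of these vanish, so $j_!$ and $j_*$ agree on this complex. Since duality exchanges $j_!$ and $j_*$, the extended pairing is non-degenerate.
\end{proof}

\begin{Def}
The \emph{signature} of an admissible kernel $K$ is $I(K):=\ind c\N(K)\in\R$.
\end{Def}

\begin{Rmk}\label{rmk:small}
If $K$ is small, then $K$ and $\gamma^*K$ have disjoint supports. Thus $\N(K)=0$ and $I(K)=0$.
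\end{Rmk}

To describe $I$ under composition we need a sign. For $a\in\{g,h\}$ let $\gamma$ act on $X^3$ by $(x,y,y')\mapsto(ax,y',a^2y)$, and set
\begin{equation}
Q_a(K):=\int_x\N\big(K(x,y)\big)\;.
\end{equation}
This is a complex on $X^2$, equipped with the direct image of the pairing \eqref{eqn:pairing}.

\begin{Lemma}\label{lem:lambda}
The complex $Q_a(K)$ is supported on $\{y'=ay\}$. There is a sign $\lambda(K)\in\{\pm1\}$, independent of $a$, such that $Q_a(K)$ is isometric to $Q_a(\R_\Delta)$ with its pairing multiplied by $\lambda(K)$.
\end{Lemma}

\begin{proof}
Substitute $y'=ay''$. Then $\gamma=a\circ\sigma$, where $a$ acts diagonally and $\sigma$ swaps $y$ and $y''$. The equivariant structure of $K$ identifies $\N(K(x,y))$ with
\begin{equation}
A:=K^*(x,y)\otimes K(x,y'')
\end{equation}
and $\gamma^*A$ with $\sigma^*A$. The pairing becomes the $G$-equivariant evaluation pairing $A\otimes\sigma^*A\to\R$, which does not involve $a$. It is non-degenerate by \eqref{eqn:nonchar}. Indeed, a covector in the microsupports of both $K(x,y)$ and $K(x,y'')$ has vanishing $y$- and $y''$-components, and so it is zero by (K1).

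By (K2) we have $\int_xA\cong\R_\Delta[-n]$ equivariantly for $G$. The direct image of the pairing is a non-zero element of
\begin{equation}
\Hom\big(\R_\Delta[-2n],\R_{X\times X}[-n]\big)=H^n_\Delta(X\times X)\cong\R\;.
\end{equation}
It is therefore a non-zero multiple of the element obtained for $K=\R_\Delta$. Rescaling the isomorphism $\int_xA\cong\R_\Delta[-n]$ makes the factor equal to $\pm1$.
\end{proof}

\begin{Prop}\label{prop:composition}
For admissible kernels $K$ and $K'$ we have
\begin{equation}\label{eqn:composition}
I(K\circ K')=\lambda(K)\,I(K')+\lambda(K'^t)\,I(K)\;.
\end{equation}
\end{Prop}

\begin{proof}
Let $K$ and $K'$ cover $\phi$ and $\phi'$. We let $\gamma$ act on $X^4$ by
\begin{equation}
\gamma(x,y,y',z):=(gx,y',g^2y,hz)\;.
\end{equation}
Then $\gamma^2$ is the diagonal action of $g^2=h^2$. Since $n$ is odd, $\gamma$ reverses the orientation. We set $F:=K(x,y)\otimes K'(y,z)$, so that $\gamma^*F=K(gx,y')\otimes K'(y',hz)$.

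\medskip\noindent\textbf{Step 1:} The pairing on $\N(F)$ is non-degenerate.

Covectors in $\MS(F)$ have no $y'$-component, and those in $\MS(\gamma^*F)$ have no $y$-component. So a common covector has neither. Its $(x,z)$-component then lies both in $\Lambda_{\phi\phi'}\cup0$ and in $\gamma^*\Lambda_{\phi\phi'}\cup0$. Hence it is zero, and \eqref{eqn:disjoint} holds.

\medskip\noindent\textbf{Step 2:} Direct images of $\N(F)$.

We have $\N(F)=\N(K(x,y))\otimes\N(K'(y,z))$ with the product pairing. The projection formula gives isometries
\begin{equation}\label{eqn:outer}
\int_x\N(F)\cong Q_g(K)\otimes\N\big(K'(y,z)\big),\qquad\int_z\N(F)\cong\N\big(K(x,y)\big)\otimes Q_h(K'^t)\;.
\end{equation}
By Verdier duality, the evaluation $F^*\otimes F\to\R$ integrates along $y$ to a perfect pairing between $\int_yF^*$ and $\int_yF=K\circ K'$ with values in $\R[-n]$. It identifies $\int_yF^*$ with $(K\circ K')^*[-n]$. The K\"unneth formula then gives
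\begin{equation}\label{eqn:middle}
\int_{y,y'}\N(F)\cong\N(K\circ K')[-n]\;.
\end{equation}
The pairing on the left is the product of two integrated evaluations, one along $y$ and one along $y'$. So it agrees with the shifted pairing on the right up to a Koszul sign depending only on $n$.

Integrating over two of the three groups of variables $x$, $(y,y')$, $z$ gives zero. For $x$ and $z$ we obtain $Q_g(K)\otimes Q_h(K'^t)$. This vanishes because the supports $\{y'=gy\}$ and $\{y'=hy\}$ are disjoint. The other two cases follow from \eqref{eqn:middle} and Lemma \ref{lem:acyclic}.

\medskip\noindent\textbf{Step 3:} A relation between three indices.

Let $O:=[0,1)^3$ and let $\p O=\{r_1r_2r_3=0\}$ be its boundary, an oriented surface. By Step 1, $\N(F)\boxtimes\R_{\p O}$ is a form of dimension $4n+2$ on $X^4\times O$. Its Witt class is zero, since $\R_{\p O}$ has the Lagrangian $\R_O\to\R_{\p O}$. Consider its direct image $\F$ under the proper map
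\begin{equation}
X^4\times O\longrightarrow Y:=CX\times C(X^2)\times CX\;.
\end{equation}
Here $r_1,r_2,r_3$ are the cone coordinates for $x$, $(y,y')$ and $z$. The class of $\F$ is zero. The only fixed point of $\gamma$ in $Y$ is the vertex, because $g$, $g^2$ and $h$ act freely.

By the end of Step 2, $\F$ vanishes wherever at least two of the $r_i$ are zero. Hence $\F=\F_1\oplus\F_2\oplus\F_3$, where $\F_i$ is extended by zero from the open face on which only $r_i$ vanishes. The faces are disjoint, so the sum is orthogonal and each summand is a form. By adjunction, the pairing on $\F_i$ is determined by its restriction to the open face. We conclude that
\begin{equation}\label{eqn:three}
\ind\F_1(K,K')+\ind\F_2(K,K')+\ind\F_3(K,K')=0\;.
\end{equation}

\medskip\noindent\textbf{Step 4:} Identification of the three terms.

By \eqref{eqn:middle} and Remark \ref{rmk:index} we have $\ind\F_2(K,K')=\varepsilon I(K\circ K')$, with a sign $\varepsilon$ independent of $K$ and $K'$. By \eqref{eqn:outer} and Lemma \ref{lem:lambda},
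\begin{equation}
\ind\F_1(K,K')=\lambda(K)\ind\F_1(\R_\Delta,K'),\qquad\ind\F_3(K,K')=\lambda(K'^t)\ind\F_3(K,\R_\Delta)\;.
\end{equation}
Moreover $\F_1(K,\R_\Delta)=0$, since a point of its support would satisfy $y'=gy$, $y=z$ and $y'=hz$. In the same way $\F_3(\R_\Delta,K')=0$. Applying \eqref{eqn:three} to the pairs $(\R_\Delta,K')$ and $(K,\R_\Delta)$ therefore gives
\begin{equation}
\ind\F_1(\R_\Delta,K')=-\varepsilon I(K'),\qquad\ind\F_3(K,\R_\Delta)=-\varepsilon I(K)\;.
\end{equation}
Inserting all this into \eqref{eqn:three} proves \eqref{eqn:composition}.
\end{proof}

\begin{Cor}\label{cor:powers}
Let $K$ be admissible with $K^t\cong K$ equivariantly. If $I(K^m)=0$ for some integer $m\neq0$, then $I(K)=0$.
\end{Cor}

\begin{proof}
From $I(\R_\Delta)=0$ and \eqref{eqn:composition} we get $|I(K^{-m})|=|I(K^m)|$. So we may assume $m>0$. Since $|I|$ is subadditive, $|I(K^j)|\leq m|I(K)|$ for all $j\geq0$. On the other hand, every power of $K$ is isomorphic to its transpose. Hence \eqref{eqn:composition} gives $|I(K^{2j})|=2|I(K^j)|$, and so $|I(K^{2^i})|=2^i|I(K)|$ for all $i$. This forces $I(K)=0$.
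\end{proof}

\section{The twist along the zero section}\label{sec:twist}

We set $U:=X\times X\setminus\Delta$ and $\Theta:=\R_U$. Up to a shift, this is the spherical twist \cite{ST} along the constant sheaf on $X$. Clearly $\Theta^t\cong\Theta$.

\begin{Lemma}
The kernel $\Theta$ is admissible and covers the identity.
\end{Lemma}

\begin{proof}
Only (K2) needs proof. We have $\Theta^*=j_*\R_U$, where $j$ is the inclusion of $U$. For $y\neq y'$ the stalk of $\Theta^{*t}\circ\Theta$ at $(y,y')$ is $H^*(X\setminus\{y\},\{y'\})$. It vanishes, because $X\setminus\{y\}$ is contractible. On the diagonal we obtain $\int_x\R_U$, which the orientation identifies equivariantly with $\R[-n]$. The other composition follows by transposition.
\end{proof}

\begin{Prop}\label{prop:twist}
We have $I(\Theta)=\rho(g)\rho(h)-1$.
\end{Prop}

\begin{proof}
Write $Y:=V\times V$ and $Y_0:=(V\times0)\cup(0\times V)$. Consider the closed sets
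\begin{equation}
P:=\big\{([x,r],[x,r'])\mid x\in X,\ r,r'\in[0,1)\big\},\qquad P':=\gamma^{-1}P\;.
\end{equation}
Then $P\cap P'=Y_0$. Moreover, $c\N(\Theta)$ is obtained from $j_*\R_{Y\setminus P}$ by restricting to $Y\setminus P'$ and extending by zero. We will obtain it from the constant sheaf by surgery.

Let $i$ be the inclusion of $P$ and $S:=i_*i^!\R_Y=i_*\om_P[-4d]$, so that $\D S=\R_{P'}$. The set $P\setminus0$ is a manifold with boundary $Y_0\setminus0$. Hence $S$ vanishes on $Y_0\setminus0$. Since $P$ is a cone over $X\times[0,1]$, its local homology at the vertex is one-dimensional. It is generated by the orientation class of the diagonal $D\cong V$ of $Y$. So the stalk $S_0$ is $\R[-2d]$, and $\Gamma_0$ acts trivially on it. We regard $S_0$ as a skyscraper on $Y$.

Let $b$ be the Poincar\'e duality form on $\R_Y$, and pull it back along $S\to\R_Y$. The complex $S\otimes\gamma^*S$ is supported at the vertex. Hence the result is also the pull-back of a pairing $\beta$ on $S_0$ along $S\to S_0$.

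To compute $\beta$, we pull back further along the morphism $\R_D[-2d]\to S$ given by the Thom class of $D$. This morphism is an isomorphism at the vertex. So $\beta$ is the product of the Thom classes of $D$ and $\gamma^{-1}D$ in $H^{4d}_{\{0\}}(Y)=\R$, that is, their local intersection number. Now $\gamma^{-1}D$ is the graph of $h^{-1}g:V\to V$, and $\dim V$ is even. Thus this number is the fixed point index of $h^{-1}g$ at the vertex. The vertex is the only fixed point in the closed cone, which is contractible, so the index is $1$. Therefore $(S_0,\beta)$ is a form with $\ind(S_0,\beta)=1$.

The morphism
\begin{equation}
S\longrightarrow A:=(\R_Y,b)\oplus(S_0,-\beta)
\end{equation}
pulls the form back to zero. Let $(A',b')$ be given by (W3). We determine $A'$ in three steps.
\begin{itemize}
\item On $Y\setminus P'$ we have $S^\perp=\R_Y$. Hence $A'$ is the cone of $S\to\R_Y$ there, which is $j_*\R_{Y\setminus P}$.
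\item On $P'\setminus0$ the stalks of both $S^\perp$ and $S$ vanish.
\item At the vertex, $A\to\R_{P'}$ is an isomorphism in degree $0$. So the stalk of $S^\perp$ maps isomorphically to the summand $S_0$ of $A$. The same is true for $S$, and therefore the stalk of $A'$ vanishes.
\end{itemize}
Thus $A'\cong c\N(\Theta)$. Since $A'\otimes\gamma^*A'=\R_{Y\setminus(P\cup P')}$, a pairing on $A'$ is determined by its restriction to $Y\setminus(P\cup P')$. There both $b'$ and the pairing of $c\N(\Theta)$ equal $b$. Lemma \ref{lem:constant} now gives
\begin{equation}
I(\Theta)=\ind(\R_Y,b)-\ind(S_0,\beta)=\rho(g)\rho(h)-1\;.\qedhere
\end{equation}
\end{proof}

\begin{Prop}\label{prop:classification}
Let $E$ be an admissible kernel covering the identity, and let $x_0\in X$. Then there is $m\in\Z$ such that $E\circ\R_{x_0}$ is isomorphic to a shift of $\Theta^m\circ\R_{x_0}$. For this $m$ the kernel $\Theta^{-m}\circ E$ is supported on the diagonal.
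\end{Prop}

\begin{proof}
By (K1) and \cite[Proposition 8.4.1]{KS}, the kernel $E$ is locally constant on $\Delta$ and on $U$. Hence $F:=E\circ\R_{x_0}$ is constant on the contractible set $X\setminus\{x_0\}$. Up to isomorphism, $F$ is determined by three data: its stalk $A$ at $x_0$, its generic stalk $C$, and the gluing map $A\to C\otimes H^*(S^{n-1})$. We regard $A$ and $C$ as graded vector spaces. The gluing map is then a pair of linear maps $a_0,a_1:A\to C$ of degrees $0$ and $1-n$.

The complex $R\Hom(F,F)$ is the fibre of
\begin{equation}\label{eqn:Kronecker}
\End(A)\oplus\End(C)\longrightarrow\Hom(A,C)^{\oplus2},\qquad(\alpha,\kappa)\longmapsto(\kappa a_i-a_i\alpha)_{i=0,1}\;.
\end{equation}
As $E$ is invertible, $R\Hom(F,F)=\R$. So \eqref{eqn:Kronecker} is onto and its kernel consists of the scalars. Counting dimensions gives $(\dim A-\dim C)^2=1$, and the ungraded pair $(a_0,a_1)$ is indecomposable. By Kronecker's classification of pencils \cite[Chapter XII]{Gan}, such a pair is determined by $\dim A$ and $\dim C$.

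The grading is unique up to a shift, because the difference of two degree operators lies in the kernel of \eqref{eqn:Kronecker}. Since $n-1$ is even, the parity operator lies in this kernel too. So $A$ and $C$ live in degrees of one and the same parity. Consequently $F$ is determined up to a shift by the pair of Euler characteristics $\pm(\chi(A),\chi(C))$, and $\chi(A)-\chi(C)=\pm1$.

This discussion applies in particular to the kernels $(\Theta[1])^m$, $m\in\Z$. The triangle $\R_{X\times X}\to\R_\Delta\to\Theta[1]$ shows that composing with $\Theta[1]$ subtracts $\chi(X;F)=\chi(A)-\chi(C)$ from both Euler characteristics. So $(\Theta[1])^m\circ\R_{x_0}$ has the pair $(1-m,-m)$. Up to sign these are all the possible pairs, which proves the first claim.

Finally, $\Theta^{-m}\circ E$ is locally constant on the connected set $U$. Its restriction to $X\times\{x_0\}$ is a shift of $\R_{x_0}$. Hence it vanishes on $U$.
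\end{proof}

\section{Fake lens spaces and positive Legendrian loops}\label{sec:fake}

We construct manifolds which violate \eqref{eqn:law}. For $n=2d-1\geq5$ we use two results from surgery theory, see \cite[Chapters 10, 13A and 14]{Wal}, \cite{Pet} and \cite{HT}.
\begin{enumerate}
\item[(S1)] Each $\theta\in L^s_{2d}(\Z G)$ is the obstruction of a normal cobordism from $B$ to a smooth manifold $B_\theta$ which is simple homotopy equivalent to $B$. With a suitable sign convention for the $G$-signature $s_\theta$ of $\theta$, we have $\rho_{B_\theta}=\rho_B+s_\theta$ on $G\setminus\{1\}$.
\item[(S2)] The homomorphism $\theta\mapsto s_\theta$ has finite kernel. Its image has finite index in the group of virtual characters $s$ with $\bar s=(-1)^ds$.
\end{enumerate}
Furthermore, $\rho$ is invariant under equivariant homeomorphisms and multiplicative under joins \cite[Chapters 14A and 14B]{Wal}, see also \cite{MW}.

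\begin{Lemma}\label{lem:violate}
Let $n\geq5$, let $|G|$ be even, and let $g\in G\setminus\{1,\tau\}$. There is $\theta$ with $s_\theta(1)=s_\theta(\tau)=0$ such that $B_{j\theta}$ satisfies $\rho(g)\rho(\tau g)=1$ for at most two integers $j$. Moreover, $|\rho_{B_{j\theta}}(g)|\to\infty$ as $j\to\infty$.
\end{Lemma}

\begin{proof}
By (S1) and (S2) it suffices to find a virtual character $s$ with $\bar s=(-1)^ds$, $s(1)=s(\tau)=0$ and $s(g)s(\tau g)\neq0$. Then $\rho(g)\rho(\tau g)$ is a polynomial of degree two in $j$. If $d$ is even, we take $s=\frac{|G|}2-\R[G/\langle\tau\rangle]$.

If $d$ is odd, no element $a$ of order larger than $2$ is conjugate to its inverse. Otherwise $X/\langle a\rangle$ would have a homeomorphism of degree $1$ inducing the inversion on $\pi_1$. But the degree of such a map is congruent to $(-1)^d$ modulo the order of $a$. So there are characters $\chi$ and $\chi'$ such that $\chi(g)$ and $\chi'(\tau g)$ are not real. A suitable integer combination of $\chi-\bar\chi$ and $\chi'-\bar\chi'$ has the required properties.
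\end{proof}

The next construction combines Wall's suspension of fake lens spaces with a family of wave fronts. It is modelled on the metrics on twisted spheres whose geodesics from one point all return, see \cite[Chapter 7]{Bes}.

\begin{Prop}\label{prop:examples}
Let $N\geq4$ be even, $n\geq7$ odd, and $G=\Z/N\subset S^1$. There are infinitely many pairwise non-homeomorphic smooth $n$-manifolds $B=X/G$ which violate \eqref{eqn:law} and for which a fibre of $S^*B$ lies on a positive Legendrian loop.
\end{Prop}

\begin{proof}
\textbf{Step 1:} The manifolds.

Let $L$ be a lens space of dimension $n-2$ with group $G$. Apply Lemma \ref{lem:violate} to $L$, and write $L_{2j\theta}=X'/G$. We claim that the bundle
\begin{equation}\label{eqn:bundle}
X'\times_GS^1\longrightarrow S^1/G
\end{equation}
is trivial with fibre $S^{n-2}$. Pass to the associated circle bundle over the normal cobordism in (S1). This gives a normal cobordism from $S^{n-2}\times S^1$ to $X'\times_GS^1$. Its obstruction lies in $L_n(\Z[\Z])$, which is isomorphic to $L_{n-1}(\Z)$ by \cite{Sha}. There it equals the restriction of $2j\theta$ to the trivial group. This restriction vanishes. If $L_{n-1}(\Z)=\Z$ the reason is $s_\theta(1)=0$, and if $L_{n-1}(\Z)=\Z/2$ it is the factor $2$.

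Hence $X'\times_GS^1$ is diffeomorphic to $S^{n-2}\times S^1$. The $h$-cobordism theorem in the infinite cyclic cover shows that $X'\cong S^{n-2}$ and that the monodromy of \eqref{eqn:bundle} is pseudo-isotopic to the identity, see \cite{Bro}. By Cerf's theorem \cite{Cer} it is isotopic to the identity. This proves the claim.

We obtain an equivariant diffeomorphism $X'\times S^1\cong S^{n-2}\times S^1$ over $S^1$. Here $G$ acts diagonally on the left, and only on $S^1$ on the right. We use it to form the smooth free $G$-manifold
\begin{equation}
X:=(X'\times D^2)\cup(D^{n-1}\times S^1)\;.
\end{equation}
Coning fibrewise shows that $X$ is equivariantly homeomorphic to the join $X'*S^1$. Thus $X$ is a homotopy sphere, and up to an overall sign $\rho_X(a)=\rho_{X'}(a)\frac{a+1}{a-1}$. Since $\tau=-1$, it follows that
\begin{equation}
\rho_X(g)\rho_X(\tau g)=\rho_{X'}(g)\rho_{X'}(\tau g)\;.
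\end{equation}
So \eqref{eqn:law} fails for all but at most two $j$. As $|\rho_X(g)|\to\infty$, infinitely many homeomorphism types occur.

\medskip\noindent\textbf{Step 2:} The Legendrian loop.

Define $w:X\to D^2$ by
\begin{equation}
w(x',z):=\tfrac12z\quad\text{on }X'\times D^2,\qquad w(v,z):=\big(1-\tfrac12|v|^2\big)z\quad\text{on }D^{n-1}\times S^1\;.
\end{equation}
It is smooth if we use $|w|$ as the collar coordinate for the gluing. It satisfies $w(ax)=aw(x)$ for $a\in G$, and it is a submersion away from the circle $\{v=0\}$. The function $f:=\operatorname{Re}w$ has exactly two critical points, a non-degenerate minimum $x_-$ and a non-degenerate maximum $x_+=\tau x_-$. The Legendrian spheres
\begin{equation}
\Lambda_t:=\big\{(x,[df_x])\mid f(x)=-\cos t\big\}\subset S^*X,\qquad0<t<\pi,
\end{equation}
form a positive isotopy. In Morse charts one sees that it extends to a smooth positive isotopy on $[0,\pi]$, from $S^*_{x_-}X$ to $S^*_{x_+}X$.

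It remains to check that $\Lambda_t$ is disjoint from its translates under $G$. For $t\in\{0,\pi\}$ this is clear. Otherwise, suppose that $\Lambda_t$ meets $a^{-1}\Lambda_t$ over a point $x$. Then at $x$ we have
\begin{equation}
\operatorname{Re}w=\operatorname{Re}(aw),\qquad d\operatorname{Re}w=c\;d\operatorname{Re}(aw)\quad\text{for some }c>0\;.
\end{equation}
If $w$ is a submersion at $x$, the second equation gives $ca=1$, so $a=1$. If $x$ lies on the circle, then $|w|=1$, and differentiating along the circle gives $\operatorname{Im}w=c\operatorname{Im}(aw)$. Together with the first equation this yields $w=aw$, so again $a=1$.

Hence the $\Lambda_t$ project to embedded Legendrian spheres in $S^*B$. They form a positive loop, because $x_-$ and $x_+$ have the same image in $B$.
\end{proof}

\section{Obstructions to positive loops in $\Cont(S^*B)$}

We restate Theorem \ref{thm:main_intro}, combined with \cite[Theorem 1.13]{FLS}, as a necessary condition.

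\begin{Thm}\label{thm:main}
Let $B$ be a closed connected manifold of odd dimension $n\geq3$ such that $\Cont(S^*B,\xi)$ contains a positive loop. Then the universal cover of $B$ is a homotopy sphere, and
\begin{equation}
\rho(g)\rho(h)=1\qquad\text{for all }g\neq h\text{ in }\pi_1(B)\text{ with }g^2=h^2\neq1\;.
\end{equation}
\end{Thm}

\begin{Rmk}\label{rmk:limits}
The first assertion is the theorem of Frauenfelder--Labrousse--Schlenk, and only the second is new. A manifold which violates the relation carries no Riemannian or Finsler metric with periodic geodesic flow, and its unit cotangent bundle carries no periodic Reeb flow.

The relation is empty if $|\pi_1(B)|$ is odd or equal to $2$, and we prove nothing new in even dimensions. We do not prove a converse. In particular, we do not know whether a manifold which satisfies the relation, but whose Atiyah--Singer invariant is not that of a linear action, can admit a positive loop.
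\end{Rmk}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:main_intro}]
By \cite{FLS} the universal cover $X$ is closed and has the integral cohomology ring of a compact rank one symmetric space. Its dimension is odd, so $X$ is a homotopy sphere. Fix $g$ and $h$ as in the statement, and let $E$ be given by Proposition \ref{prop:loop}. It is a composition of small admissible kernels. Hence $I(E)=0$ by Remark \ref{rmk:small} and Proposition \ref{prop:composition}.

Let $m$ be as in Proposition \ref{prop:classification}. Since $E\circ\R_{x_0}$ is not a shift of $\R_{x_0}$, we have $m\neq0$. The kernel $\Theta^{-m}\circ E$ is supported on the diagonal, so it is small. Thus
\begin{equation}
0=I(\Theta^{-m}\circ E)=\pm I(\Theta^{-m})\pm I(E)=\pm I(\Theta^{-m})\;.
\end{equation}
Corollary \ref{cor:powers} gives $I(\Theta)=0$. By Proposition \ref{prop:twist} this means $\rho(g)\rho(h)=1$.
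\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro} and Theorem \ref{thm:Legendrian_intro}]
Part (1) of the corollary follows from Theorem \ref{thm:main} and Lemma \ref{lem:violate}. Theorem \ref{thm:Legendrian_intro} follows from Theorem \ref{thm:main} and Proposition \ref{prop:examples}.

For part (2), let $G$ be $\Z/4$ or $\Z/6$, let $d$ be odd, and let $B$ admit a positive loop. Then $B=X/G$ with a homotopy sphere $X$. In \eqref{eqn:rho} we may take $r$ to be the order of $\Omega_n(BG)$, which is independent of $B$. The numbers $r\rho(a)$ are values of a virtual character, so they lie in $\Z[i]$ or in $\Z[e^{2\pi i/6}]$. For $a\neq1,\tau$ they divide $r^2$ by \eqref{eqn:law}. Both rings have finitely many units, so only finitely many values occur. The number $\rho(\tau)$ is real and, since $d$ is odd, also purely imaginary. Hence it is zero, and there are only finitely many possible functions $\rho$.

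Finally, $B$ has the homotopy type of one of finitely many lens spaces, and the Whitehead group of $G$ vanishes. Each of these lens spaces has finitely many smooth normal invariants, being an odd-dimensional rational homology sphere. The manifolds with a given normal invariant are of the form $B_\theta$ for a fixed one of them. Since $d$ is odd we have $s_\theta(1)=0$. So by (S1) and (S2) the function $\rho$ determines $\theta$ up to finitely many choices. This proves part (2).
\end{proof}

\end{document}
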